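\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A positive proportion of numerical semigroups are not Weierstrass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a positive proportion of the numerical semigroups of large genus define non-smoothable monomial curves, and so are not Weierstrass semigroups.
\end{abstract}

\maketitle

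\section{Introduction}

Let $K$ be an algebraically closed field of any characteristic, and $\Lambda$ a {\it numerical semigroup}, that is, a submonoid of $\N$ with finite complement. The elements of $\N\setminus\Lambda$ are the {\it gaps}, and their number is the {\it genus}. One calls $\Lambda$ a {\it Weierstrass semigroup} if there are a smooth connected projective curve $C$ over $K$ and a point $P\in C$ such that $\Lambda$ is the set of pole orders at $P$ of the nonzero functions regular on $C\setminus\{P\}$. The problem of recognizing Weierstrass semigroups goes back to Hurwitz \cite{Hu}.

Many examples of both kinds are known. Eisenbud and Harris \cite{EH} realized a large class of semigroups of small weight, later enlarged by Pflueger \cite{Pf}. The first non-Weierstrass semigroups are due to Buchweitz \cite{Bu1}, who observed that in a Weierstrass semigroup of genus $g\geq 2$, the sums of $k\geq 2$ gaps take at most $(2k-1)(g-1)$ values. Further ones were obtained by Torres \cite{To} from double covers, and by Eisenbud and Schreyer \cite{ES} from free resolutions. However, answering a question of Komeda \cite{Ko}, Kaplan and Ye \cite{KY} proved that the semigroups excluded by Buchweitz's criterion have density zero when counted by genus, and that so do those realized in \cite{EH}. This left open whether almost all numerical semigroups are Weierstrass; see \cite{KY} and the survey \cite{Ka}.

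We prove that they are not. Write $n_g$ for the number of numerical semigroups of genus $g$.

\begin{theorem}\label{t:intro}
There is a constant $c>0$ such that, for all large $g$, at least $c\,n_g$ numerical semigroups of genus $g$ are not Weierstrass over any algebraically closed field.
\end{theorem}

We know of no earlier obstruction that applies to a positive proportion of semigroups. Our constant $c$ is very small, and we do not decide whether Weierstrass semigroups have density zero; see Example \ref{ex}.

The proof takes place in deformation theory. Filtering by pole order degenerates $C\setminus\{P\}$ to the monomial curve with coordinate ring $K[\Lambda]=K[t^i:i\in\Lambda]$, so a Weierstrass semigroup has a Gr\"obner smoothing, for a weight order. We show that the semigroups counted in Theorem \ref{t:intro} have no smoothing at all: every deformation of $K[\Lambda]$ keeps a singular point, whose embedding dimension does not even drop (Theorem \ref{t:section}).

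The plan comes from Huang, Tarasova, Varbaro and Witt \cite{HTVW}, who proved that trees are the only Gr\"obner smoothable graphs. They treat all the Gr\"obner deformations of a given graph at once. Certain terms are ruled out by $S$-polynomials, others are removed by changes of variables that preserve the special fiber, and an induction based on projecting from a point locates a singularity in every deformation. We carry this plan over from graphs to semigroups, without using any statement of \cite{HTVW}. Here the $S$-polynomials show that the projection from a suitable point is a rational curve, and the point is then singular.

\begin{remark}
The same argument produces Gorenstein monomial curves that are not smoothable (Corollary \ref{c:gor}). For symmetric semigroups that are not Weierstrass see \cite{To}, and for non-smoothable Gorenstein curves that are cones over points see \cite{St}.

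Other ingredients have predecessors as well. The singular curves that appear as deformations are of the kind used by Mumford \cite{Mu} to prove that non-smoothable curve singularities exist. The principle that a first-order computation can confine all deformations to a family of singular schemes is that of Iarrobino and Emsalem \cite{IE}, developed by Jelisiejew \cite{Je} for finite schemes. The linear equations in Definition \ref{d:taut} are a form of Buchweitz's description of $T^1$ for a monomial curve \cite{Bu2}.
\end{remark}

\section{Notations and preliminary results}

All intervals are intervals of integers, although their endpoints may be real. Let $\Lambda\neq\N$ be a numerical semigroup. We denote by $m\geq 2$ its smallest nonzero element, and by $e$ the number of its minimal generators, which is the embedding dimension of $K[\Lambda]$ at the origin.

A {\it deformation} of $K[\Lambda]$ is a flat, finitely generated $K[[\eps]]$-algebra $\R$ together with an isomorphism $\R/\eps\R\cong K[\Lambda]$. We call $K[\Lambda]$ {\it smoothable} if, for some deformation, the generic fiber $\R[1/\eps]$ is smooth over $K((\eps))$. The next statement is the easy direction of a theorem of Pinkham \cite{Pi}.

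\begin{proposition}\label{p:pinkham}
If $\Lambda$ is a Weierstrass semigroup, then $K[\Lambda]$ is smoothable.
\end{proposition}

\begin{proof}
Let $(C,P)$ realize $\Lambda$, and put $H_n=H^0(C,\mathcal O_C(nP))$. The graded domain $\R'=\bigoplus_{n\geq 0}H_n\eps^n$ is flat over $K[\eps]$. Taking leading terms with respect to a local parameter $t^{-1}$ at $P$ identifies $\R'/\eps\R'=\bigoplus_n H_n/H_{n-1}$ with $K[\Lambda]$. In particular $\R'$ is finitely generated. Since $\R'[1/\eps]=\mathcal O_C(C\setminus\{P\})[\eps,\eps^{-1}]$, the deformation $\R'\otimes_{K[\eps]}K[[\eps]]$ has a smooth generic fiber.
\end{proof}

To compare our count with $n_g$ we need the following theorem. Throughout, $\gamma=(1+\sqrt5)/2$.

\begin{theorem}[Zhai \cite{Zh}]\label{t:zhai}
The sequence $n_g/\gamma^g$ converges to a finite positive limit.
\end{theorem}

Now fix a deformation $\R$ and an element $x\in\R$ lifting $t^m$. For $n\geq1$ set
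\[B_n=K[\eps]/(\eps^n),\qquad R_n=\R/\eps^n\R,\qquad L_n=R_n[1/x].\]
Thus $R_1=K[\Lambda]$ and $L_1=K[t,t^{-1}]$. An element of $L_n$ {\it lifts} its image in $L_1$.

\begin{lemma}\label{l:basis}
For every $n\geq 1$ the following hold.
\begin{enumerate}
\item Any family in $L_n$ lifting $(t^i)_{i\in\Z}$ is a $B_n$-basis of $L_n$.
\item Any family in $R_n$ lifting $(t^i)_{i\in\Lambda}$ is a $B_n$-basis of $R_n$, and $R_n\to L_n$ is injective.
\item If $\tau\in L_n$ lifts $t$, then $\tau$ is a unit and $L_n=B_n[\tau,\tau^{-1}]$. Any family in $B_n[\tau]$ lifting $(t^i)_{i\in\N}$ is a $B_n$-basis of $B_n[\tau]$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $M$ is a flat module over the Artinian local ring $B_n$, any lift of a basis of $M/\eps M$ is a basis of $M$. This gives (1) and the first claim of (2). The map $R_n\to L_n$ is injective because it sends a basis to part of a basis. For (3), $\tau$ is a unit since $\eps$ is nilpotent. Its powers form a basis of $L_n$ by (1), so $B_n[\tau]$ is free and the first sentence applies to it.
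\end{proof}

The combinatorics of $\Lambda$ will enter through the sets
\[A=\{a\in\N: m+a\in\Lambda\},\qquad D=\{d\geq1: 2m-d\notin\Lambda\},\]
and, for $\ell\geq1$,
\[A_\ell=\{a\in A: a<\ell,\ a\neq \ell-m\}.\]
Note that $D$ contains every $d>2m$. We will often use the implication
\begin{equation}\label{e:active}
a,b\in A,\quad \ell-a-b\in D\quad\implies\quad a,b\in A_\ell.
\end{equation}
Indeed, put $d=\ell-a-b$. Then $a<\ell$ since $d\geq 1$, and $a=\ell-m$ would give $2m-d=m+b\in\Lambda$. The same applies to $b$.

\begin{definition}\label{d:taut}
A function $\varphi:A_\ell\to K$ is {\it $\ell$-additive} if
\[\varphi(a)+\varphi(b)=\varphi(a')+\varphi(b')\]
for all $a,b,a',b'\in A$ with $a+b=a'+b'$ and $\ell-a-b\in D$. It is {\it affine} if $\varphi(a)=\alpha+a\beta$ for some $\alpha,\beta\in K$. The semigroup $\Lambda$ is {\it taut} (over $K$) if:
\begin{enumerate}
\item[(T1)] $1\in A$, and every $s\in\N$ with $2m+s\in\Lambda$ belongs to $A+A$.
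\item[(T2)] For every $\ell\geq1$, all $\ell$-additive functions are affine.
\end{enumerate}
\end{definition}

Under (T1) the minimal generators of $\Lambda$ are its elements in $[m,2m-1]$. Hence $e=|A\cap[0,m-1]|\geq2$.

\begin{remark}
In the next section we first show that the singularity of a taut semigroup survives in every deformation. We then give a sufficient condition for tautness that does not involve $K$, and check that it holds with high probability once the two ends of $\Lambda\cap[m,2m-1]$ have been prescribed.
\end{remark}

\section{Proof of the main result}

We keep the deformation $\R$ and the notation of the previous section.

\begin{definition}
An {\it adapted pair of order $n$} consists of a lift $\tau\in L_n$ of $t$ and a lift $f\in B_n[\tau]$ of $t^m$ such that
\[R_n\subseteq B_n+fB_n[\tau].\]
\end{definition}

For instance, $(t,t^m)$ is adapted of order $1$. Geometrically, $R_n\cap fB_n[\tau]$ is the ideal of a $B_n$-point of the curve. The elements of this ideal are polynomials in $\tau$ up to the common factor $f$, so the projection from that point is parametrized by $\tau$.

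\begin{lemma}\label{l:lift}
If $\Lambda$ is taut, every adapted pair of order $n$ is the image of an adapted pair of order $n+1$.
\end{lemma}

\begin{proof}
Write $B=B_{n+1}$, $R=R_{n+1}$, $L=L_{n+1}$ and $\eta=\eps^n$. Since $\eps\eta=0$, the product $\eta y$ depends only on the image of $y\in L$ in $K[t,t^{-1}]$. So we may write $\eta h$ for a Laurent polynomial $h$ in $t$. Choose any $\tau\in L$ and $f\in B[\tau]$ mapping to the given pair. Both are units of $L$.

\medskip

{\it Step 1: The error terms.} For $a\in A$ choose $x_a\in R$ lifting $t^{m+a}$. Its image in $R_n$ lies in $B_n+fB_n[\tau]$, and its component in $B_n$ is divisible by $\eps$. After subtracting an element of $\eps B$ from $x_a$, we may assume that this component is zero. Then
\begin{equation}\label{e:xa}
x_a=f\,(p_a+\eta r_a),\qquad r_a=\sum_{\ell>a}\varphi_\ell(a)\,t^{a-\ell},
\end{equation}
where $p_a\in B[\tau]$ lifts $t^a$, the $\varphi_\ell(a)$ are in $K$, and each sum is finite. By Lemma \ref{l:basis}, the elements $1$ and $x_a$, $a\in A$, form a basis of $R$. Together with the elements $f^2\tau^{i-2m}$, $i\in\Z\setminus\Lambda$, they form a basis of $L$.

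\medskip

{\it Step 2: Each $\varphi_\ell$ is $\ell$-additive on $A_\ell$.} Let $a,b,a',b'\in A$ satisfy $a+b=a'+b'$ and $d=\ell-a-b\in D$. By \eqref{e:xa}, the $S$-polynomial $x_ax_b-x_{a'}x_{b'}$ equals $f^2(q+\eta\theta)$, where
\[q=p_ap_b-p_{a'}p_{b'}\in\eps B[\tau],\qquad \theta=t^br_a+t^ar_b-t^{b'}r_{a'}-t^{a'}r_{b'}.\]
By (T1) and Lemma \ref{l:basis}, the $B$-module $B[\tau]$ is spanned by the products $p_up_v$, with $u,v\in A$, and the powers $\tau^s$, with $s\in\N$ and $2m+s\notin\Lambda$. So there is a finite expression
\[q=\eps\sum_{u,v}\lambda_{uv}\,p_up_v+\sum_{\substack{s\geq0\\ 2m+s\notin\Lambda}}\mu_s\tau^s,\qquad \lambda_{uv},\mu_s\in B.\]
Now $\eps f^2p_up_v=\eps x_ux_v$ belongs to $R$, because $\eps\eta=0$. Reducing the $S$-polynomial by these products, we find that
\[\sum_s\mu_sf^2\tau^s+\eta\, t^{2m}\theta\in R.\]
Expand this element in the basis of $L$ from Step 1. Since $2m-d\notin\Lambda$, the element $f^2\tau^{-d}$ belongs to that basis, and its coefficient must vanish. The first sum does not contribute to it, as $s\geq0>-d$. Hence the coefficient of $t^{-d}$ in $\theta$ is zero, that is,
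\[\varphi_\ell(a)+\varphi_\ell(b)-\varphi_\ell(a')-\varphi_\ell(b')=0.\]

\medskip

{\it Step 3: A change of variables.} By (T2) there are $\alpha_\ell,\beta_\ell\in K$ with $\varphi_\ell(a)=\alpha_\ell+a\beta_\ell$ for all $a\in A_\ell$. For $\ell>m+1$ we have $0,1\in A_\ell$, so $\alpha_\ell$ and $\beta_\ell$ are determined by the finite sums $r_0$ and $r_1$. Therefore
\[\alpha=\sum_{\ell\geq1}\alpha_\ell t^{-\ell}\qquad\text{and}\qquad\beta=\sum_{\ell\geq1}\beta_\ell t^{-\ell}\]
are Laurent polynomials. Put $\tau'=\tau(1+\eta\beta)$ and $f'=f(1+\eta\alpha)$. These have the same images in $L_n$ as $\tau$ and $f$. Regarding $p_a$ as a polynomial, we have $p_a(\tau')=p_a(\tau)+\eta\, a\beta t^a$, and so
\[x_a=f'\Big(p_a(\tau')+\eta\big(r_a-(\alpha+a\beta)t^a\big)\Big).\]
For $\ell>a$, the coefficient of $t^{a-\ell}$ in $r_a-(\alpha+a\beta)t^a$ is $\varphi_\ell(a)-\alpha_\ell-a\beta_\ell$. It vanishes unless $\ell=a+m$. Thus $t^{-m}$ is the only negative power that can remain, and $\eta f't^{-m}=\eta$. We conclude that
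\[x_a=f'p'_a+\eta c_a,\]
where $c_a\in K$ and $p'_a\in B[\tau']$ lifts $t^a$. In particular $R\subseteq B+f'B[\tau']$.

\medskip

{\it Step 4: $f'$ is a polynomial in $\tau'$.} This is true modulo $\eta$, so $f'\in\eta h+B[\tau']$ for some $h\in t^{-1}K[t^{-1}]$. For $a\in\{0,1\}$, the product $(f'p'_0)(f'p'_a)$ lies in $R$, hence in $B+f'B[\tau']$. Dividing by $f'$, we get
\[\eta\,ht^a\in Bf'^{-1}+B[\tau'].\]
The element $f'^{-1}$ and the powers $\tau'^{\,i}$, $i\neq-m$, form a basis of $L$. So no negative power of $t$ other than $t^{-m}$ occurs in $ht^a$. For $a=0$ this says that $h\in Kt^{-m}$. For $a=1$ it then says that $h=0$, because $m\geq2$. Hence $(\tau',f')$ is an adapted pair.
\end{proof}

\begin{theorem}\label{t:section}
Let $\Lambda$ be taut. The generic fiber of any deformation of $K[\Lambda]$ has a rational point, specializing to the origin, at which it has dimension at most $1$ and embedding dimension at least $e$. In particular, $K[\Lambda]$ is not smoothable and $\Lambda$ is not Weierstrass.
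\end{theorem}

\begin{proof}
By Lemma \ref{l:lift} there are adapted pairs $(\tau_n,f_n)$ of all orders $n\geq 1$, each mapping to the previous one. By Lemma \ref{l:basis}, the elements $\tau_n^if_n^j$ with $0\leq i<m$ and $j\geq0$ form a basis of $B_n[\tau_n]$. So each $y\in R_n$ can be written uniquely as
\[y=c+f_n\sum_{i=0}^{m-1}c_i\tau_n^i+f_n^2z,\qquad c,c_i\in B_n,\quad z\in B_n[\tau_n].\]
Take $e$ variables $u_a$, indexed by $a\in A\cap[0,m-1]$, and let $(u)$ be the ideal they generate. The rule $y\mapsto c+\sum_ac_au_a$ is a homomorphism of $B_n$-algebras $R_n\to B_n[u]/(u)^2$. These maps are compatible, so in the limit they give a homomorphism of $K[[\eps]]$-algebras
\[\pi:\R\longrightarrow K[[\eps]][u]/(u)^2.\]
Modulo $\eps$, it sends $t^{m+a}$ to $u_a$. Its target is a finite $K[[\eps]]$-module, so $\pi$ is surjective by Nakayama's lemma.

Let $\mathfrak p=\pi^{-1}((u))$. After inverting $\eps$, the prime $\mathfrak p$ defines a $K((\eps))$-rational point of the generic fiber, whose tangent space has dimension at least $e\geq 2$. On the other hand, $\mathfrak p$ is strictly contained in the maximal ideal $\mathfrak p+\eps\R$ of the origin of the special fiber, which has height $2$. So $\mathfrak p$ has height at most $1$, and the point is singular. The last assertion follows from Proposition \ref{p:pinkham}.
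\end{proof}

It remains to find many taut semigroups. The following condition says that $A$ and $D$ start with a long interval and contain certain small patterns at every larger scale.

\begin{definition}\label{d:rich}
Let $N\geq100$ be an integer. The semigroup $\Lambda$ is {\it $N$-rich} if $m>N$, $[0,N]\subseteq A$, $[1,N]\subseteq D$, and the following hold for every integer $k>N$.
\begin{enumerate}
\item[(R1)] If $2m+k\in\Lambda$, there is $a\in[k/3,k/2]$ with $a\in A$ and $k-a\in A$.
\item[(R2)] Let $p_1,p_2,p_3\in[0,k]$ and $q_1,q_2\in[k/10,k]$, not necessarily distinct, satisfy $p_i+q_j\neq m$ for all $i,j$. Then there are at least four $b\in[0,k/20]$ such that $p_i+b\in A$ and $q_j-b\in D$ for all $i,j$.
\end{enumerate}
\end{definition}

The restriction $p_i+q_j\neq m$ cannot be dropped, since $m\notin A+D$.

\begin{lemma}\label{l:rich}
An $N$-rich semigroup is taut over every field.
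\end{lemma}

\begin{proof}
Condition (T1) follows from $[0,N]\subseteq A$ and (R1). For (T2), let $\varphi$ be $\ell$-additive. If $\ell\leq N$, then $A_\ell=[0,\ell-1]$ and $[1,\ell]\subseteq D$. So $\varphi(a)+\varphi(0)=\varphi(a-1)+\varphi(1)$ for $2\leq a<\ell$, and $\varphi$ is affine. From now on let $\ell>N$, and set $U=A_\ell\cap[0,2\ell/3]$.

\medskip

{\it Step 1: For $h\geq1$, the difference $\varphi(a+h)-\varphi(a)$ is the same for all $a$ with $a,a+h\in U$.} Let $a_1,a_2$ be two such elements. Apply (R2) with $k=\ell$, $(p_1,p_2,p_3)=(0,h,h)$ and $q_j=\ell-a_j-h\geq\ell/3$. This is allowed, because neither $a_j$ nor $a_j+h$ equals $\ell-m$. We obtain $b$ with $b,b+h\in A$ and $\ell-a_j-h-b\in D$ for $j=1,2$. Additivity gives
\[\varphi(a_j+h)-\varphi(a_j)=\varphi(b+h)-\varphi(b)\qquad (j=1,2).\]
We denote the common difference by $\delta_h$, whenever such an $a$ exists.

\medskip

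{\it Step 2: $\varphi$ is affine on $U$.} Let $1\leq h\leq\ell/2$. Apply (R2) with $k=\ell$, $(p_1,p_2,p_3)=(0,1,h)$, and any $q_1=q_2\in[\ell/10,\ell]$ different from $m$, $m-1$ and $m-h$. For at least one of the four resulting values of $b\leq \ell/20$, none of $b,b+1,b+h$ equals $\ell-m$. These three elements then lie in $U$. Hence $\delta_h$ is defined, and $\delta_h=\delta_1+\delta_{h-1}$ if $h\geq2$. It follows that $\delta_h=h\delta_1$ for $1\leq h\leq\ell/2$.

The case $h=\lfloor\ell/3\rfloor$ also provides an element $a_0=b+h$ of $U$ in $[\ell/3-1,23\ell/60]$. Every $a\in U$ satisfies $|a-a_0|\leq\ell/2$, so $\varphi(a)=\varphi(a_0)+(a-a_0)\delta_1$.

\medskip

{\it Step 3: $\varphi$ is affine on $A_\ell$.} Affine functions are $\ell$-additive, so we may subtract one and assume that $\varphi$ vanishes on $U$. Let $a\in A_\ell\setminus U$ and $j=\ell-a$. Then $1\leq j<\ell/3$ and $j\neq m$. There is $b\in A$ with $j-b\in D$: take $b=0$ if $j\leq N$, and otherwise apply (R2) with $k=j$, all $p_i=0$ and $q_1=q_2=j$.

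Put $s=a+b$, so that $2\leq s<\ell$, $\ell-s\in D$ and $2m+s\in\Lambda$. We can write $s=a'+b'$ with $a',b'\in A$ both at most $2s/3$. This is (R1) if $s>N$, and otherwise we take $a'=\lfloor s/2\rfloor$. By \eqref{e:active}, the elements $b,a',b'$ belong to $A_\ell$, and hence to $U$. Thus $\varphi(a)=\varphi(a')+\varphi(b')-\varphi(b)=0$.
\end{proof}

We now introduce two random semigroups with smallest nonzero element $m$. In both cases $N\geq100$ and $m\geq1000N$.

\begin{enumerate}
\item[(W)] To a word $w=w_1\cdots w_{m-1}$ in the letters $1$ and $2$, associate the semigroup
\[\Lambda_w=\{0,m\}\cup\{m+i:w_i=1\}\cup[2m,\infty).\]
Its genus is the sum $|w|$ of the letters. Let the first $N$ letters be $1$ and the last $N$ letters be $2$. Choose the others independently, equal to $1$ with probability $\gamma^{-1}$ and to $2$ with probability $\gamma^{-2}$.

\smallskip

\item[(S)] Let $m$ be even. Let $Y\subseteq[0,m-1]$ contain $[0,N]$ and exactly one element of each pair $\{a,m-1-a\}$. For $N<a<m/2$ these choices are made independently and uniformly, and we again call them letters. Put
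\[\Lambda=\{0\}\cup(m+Y)\cup\big([2m,\infty)\setminus\{3m-1\}\big).\]
This is a semigroup because $m-1\notin Y+Y$. It is {\it symmetric}: for $i\in\Z$, exactly one of $i$ and $3m-1-i$ lies in $\Lambda$. Consequently $D=A+1$.
\end{enumerate}

In both models $[0,N]\subseteq A$ and $[1,N]\subseteq D$. For $k>N$, let $E_k$ be the event that (R1) or (R2) fails for this value of $k$.

\begin{lemma}\label{l:prob}
There are constants $C,\kappa>0$, independent of $N$ and $m$, such that in both models $\Pr(E_k)\leq C\exp(-\kappa k)$ for all $k>N$.
\end{lemma}

\begin{proof}
Call {\it requirement} a statement ``$a\in A$'' with $a\geq0$, or ``$d\in D$'' with $d\geq1$. The number $a$ or $d$ is its {\it argument}. In both models a requirement is always true, or never true, or prescribes for one random letter a value of probability at least $1/3$. Moreover:
\begin{enumerate}
\item A requirement that is never true has its argument in the set
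\[[m-N-1,m]\cup\{2m-1,2m\},\]
which has $N+4$ elements.
\item Two requirements prescribe different values for one letter only if they are ``$a\in A$'' and ``$d\in D$'' with $a+d=m$, or, in model (S), if they are ``$a,a'\in A$'' with $a+a'=m-1$ or ``$d,d'\in D$'' with $d+d'=m+1$.
\end{enumerate}

An {\it instance} is either condition (R1), when $2m+k\in\Lambda$, or condition (R2) for one admissible choice of the $p_i$ and $q_j$. The list of instances is not random, and there are at most $(k+1)^5+1$ of them. Fix one. Each candidate $a\in[k/3,k/2]$, respectively $b\in[0,k/20]$, is a {\it trial}, which succeeds if at most five requirements all hold.

Discard the trials involving one of the situations in (1) or (2). In (R1) there is no conflict as in (2), because $k\neq m-1$ in model (S). In (R2) the first kind of conflict is excluded by $p_i+q_j\neq m$, and the other two kinds affect at most four values of $b$. So at most $5(N+4)+4\leq6N$ trials are discarded. If $k<m/4$, all arguments are smaller than $m/3$ and none is discarded. If $k\geq m/4$, then $6N\leq k/40$. In either case at least $k/40$ trials remain, and each succeeds with probability at least $3^{-5}$.

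A random letter determines at most two arguments for each type of requirement, so it is involved in at most ten trials. Hence each trial shares letters with at most $45$ others. We can therefore select at least $k/1840$ of the remaining trials that involve pairwise disjoint sets of letters, and these are independent. Split them into four groups of size at least $\lfloor k/7360\rfloor$. If the instance fails, some group contains no success. Thus
\[\Pr(E_k)\leq 4\big((k+1)^5+1\big)\,(1-3^{-5})^{\lfloor k/7360\rfloor},\]
which gives the claim.
\end{proof}

From now on, fix $N\geq100$ so large that
\begin{equation}\label{e:N}
\sum_{k>N}C\exp(-\kappa k)<\frac1{20}.
\end{equation}

\begin{theorem}\label{t:count}
For all large $g$, there are at least $\frac12\gamma^{g-3N}$ numerical semigroups of genus $g$ that are $N$-rich.
\end{theorem}

\begin{proof}
Let $\nu_n$ be the number of words in the letters $1$ and $2$ with sum $n$. These are the Fibonacci numbers with $\nu_0=\nu_1=1$, so $\gamma^{n-1}\leq\nu_n\leq\gamma^n$. Let $g\geq2000N$, and let $\mathcal W$ be the set of words $w$ with $|w|=g$ whose first $N$ letters are $1$ and whose last $N$ letters are $2$. Then
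\[|\mathcal W|=\nu_{g-3N}\geq\gamma^{g-3N-1},\]
and distinct words give distinct semigroups $\Lambda_w$ of genus $g$. The length $m-1$ of a word in $\mathcal W$ lies in $[g/2,g]$, so $m\geq1000N$. For each $k>N$, we bound the number of $w\in\mathcal W$ for which $E_k$ occurs.

\medskip

{\bf Case I: $k>g/20$.} In model (W) with parameter $m$, each word of $\mathcal W$ of length $m-1$ has probability $\gamma^{-(g-3N)}$. There are at most $g$ values of $m$. By Lemma \ref{l:prob}, the number in question is at most $g\,\gamma^{g-3N}C\exp(-\kappa k)$.

\medskip

{\bf Case II: $N<k\leq g/20$.} Here $m>10k$, so the conditions $2m+k\in\Lambda$ and $p_i+q_j\neq m$ hold automatically. All requirements concern $A\cap[0,2k]$ or $D\cap[1,k]$. Hence $E_k$ depends only on the word $u$ formed by the first $2k$ letters and the word $v$ formed by the last $k$ letters, by a rule that does not involve $m$.

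In model (W), with any $m>g/2$, such a pair $(u,v)$ has probability $\gamma^{-(|u|+|v|-3N)}$. The number of words in $\mathcal W$ that begin with $u$ and end with $v$ is
\[\nu_{g-|u|-|v|}\leq\gamma^{g-3N}\cdot\gamma^{-(|u|+|v|-3N)}.\]
Summing over the pairs in $E_k$, we find that the number in question is at most $\gamma^{g-3N}C\exp(-\kappa k)$.

\medskip

For large $g$ we have $g\sum_{k>g/20}C\exp(-\kappa k)<1/20$. Together with \eqref{e:N}, this shows that $\Lambda_w$ is $N$-rich for at least
\[\gamma^{g-3N}\Big(\frac1\gamma-\frac1{10}\Big)>\frac12\gamma^{g-3N}\]
words $w\in\mathcal W$.
\end{proof}

\begin{corollary}\label{c:main}
There is $c>0$ such that, for all large $g$, at least $c\,n_g$ numerical semigroups $\Lambda$ of genus $g$ have the property that $K[\Lambda]$ is not smoothable for any $K$. In particular, Theorem \ref{t:intro} holds.
\end{corollary}

\begin{proof}
By Lemma \ref{l:rich} and Theorem \ref{t:section}, every $N$-rich semigroup has this property and is not Weierstrass. Now compare Theorem \ref{t:count} with Theorem \ref{t:zhai}.
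\end{proof}

\begin{corollary}\label{c:gor}
For every even $m\geq1000N$, there are at least $2^{m/2-N-2}$ numerical semigroups $\Lambda$ with smallest nonzero element $m$ such that $K[\Lambda]$ is Gorenstein and not smoothable.
\end{corollary}

\begin{proof}
Model (S) has $2^{m/2-N-1}$ equally likely outcomes. By Lemma \ref{l:prob} and \eqref{e:N}, more than half of them are $N$-rich. They are all symmetric, which by \cite{Ku} is equivalent to $K[\Lambda]$ being Gorenstein.
\end{proof}

\begin{example}\label{ex}
Suppose that $\Lambda$ contains $[2m,\infty)$. Choose monic polynomials $f\in K[t]$ of degree $m$, and $p_a\in K[t]$ of degree $a$ for $a\in A\cap[0,m-1]$. Then
\[K+\sum_a K\,fp_a+f^2K[t]\]
is a subalgebra of $K[t]$ whose semigroup of degrees is $\Lambda$. Filtering by degree, as in Proposition \ref{p:pinkham}, gives a deformation of $K[\Lambda]$. If $f$ has distinct roots, the singular point of this curve has $m$ branches. So the curves in Theorem \ref{t:count} are far from rigid, although their embedding dimension cannot drop.

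Tautness, on the other hand, cannot account for almost all semigroups. Suppose that $1\in A$ and $2m-1\in\Lambda$, so that $1\notin D$. Take $a\in A$ with $a>m$, and let $\ell=a+1$. Then $a$ occurs in none of the equations of Definition \ref{d:taut}. Its indicator function is $\ell$-additive, and it is not affine because it vanishes at $0$ and $1$. The words that begin and end with $1$ show that this happens for a positive proportion of semigroups.

Whether such semigroups are also typically non-Weierstrass, and hence whether Weierstrass semigroups might have density zero, is not answered by our argument.
\end{example}

\end{document}
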